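\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\gm}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\A}{\mathbf A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}
\title{A Wiener Criterion in Arbitrary Domains for the\\ Singular Sub-Critical Parabolic $p$-Laplacian}
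\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the regular boundary points of an arbitrary bounded open subset of space-time for the parabolic $p$-laplacian, for all $1<p<2$. The criterion is the divergence, at every height, of a series of capacitary potentials. It covers the sub-critical range $(1,\frac{2N}{N+1}]$, which the recent criterion of Avelin and Parviainen leaves open. We also prove a sufficient and a necessary Wiener test in terms of capacities. These two tests differ only in their exponents.
\end{abstract}

\section{Introduction}
Let $\Om$ be a bounded open set in $\R^{N+1}$, $N\ge2$. Nothing is assumed on its boundary. We consider the equation
\begin{equation}\label{eq}
u_t-\Delta_pu=0,\qquad \Delta_pu=\operatorname{div}\A(Du),\quad \A(Du)=|Du|^{p-2}Du,\qquad 1<p<2,
\end{equation}
and we are mainly interested in the sub-critical range $1<p\le p_*:=\frac{2N}{N+1}$.

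A point $\xi_o\in\partial\Om$ is \emph{regular} if, for every $\psi\in C(\partial\Om)$, the upper Perron solution $\overline H\psi$ tends to $\psi(\xi_o)$ at $\xi_o$. We take $\xi_o=0$ and write $F=\R^{N+1}\setminus\Om$. For $\xi=(x,t)$ and $\rho>0$ we set
\[
\|\xi\|=\max\{|x|,|t|^{1/p}\},\qquad \cQ_\rho=B_\rho\times(-\rho^p,\rho^p),\qquad Q_\rho=B_\rho\times(-\rho^p,0].
\]
The letter $\gm$ denotes positive constants that depend only on $N$ and $p$, unless otherwise stated.

Fix any sequence of radii $\rho_j\downarrow0$ with
\begin{equation}\label{radii}
\ln\ln(\rho_j/\rho_{j+1})\ge(\ln j)^3\quad\text{for all large }j.
\end{equation}
One may take $\rho_j=2^{-2^j}$, or $\rho_j=\exp(-e^{\sqrt j})$, for which $\rho_{j+1}=\rho_j^{1+o(1)}$. For a height $\lm>0$ define
\begin{align*}
F_j&=\{(x,t)\in F:\ t\le0,\ \rho_{j+2}\le\|(x,t)\|\le\rho_j\},\\
\cP_j(\lm)&=\inf\{V(0):\ V\ge0\text{ is super-parabolic in }\cQ_{2\rho_j},\ V\ge\lm\text{ on }F_j\}.
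\end{align*}
Thus $\cP_j(\lm)$ is the value at the origin of the capacitary potential of the compact set $F_j$, which lies at a positive distance from the origin. Our main result is the following.

\begin{theorem}\label{T1}
Let $1<p<2$. The point $0\in\partial\Om$ is regular for \eqref{eq} if and only if
\begin{equation}\label{wiener}
\sum_{j}\cP_j(\lm)=\infty\qquad\text{for every }\lm>0.
\end{equation}
\end{theorem}

The partial sums of the series control the modulus of continuity.

\begin{corollary}\label{C1}
There is $\bar\gm$, depending only on $N$, $p$ and $\{\rho_j\}$, with the following property. Let $\psi\in C(\partial\Om)$, $\om=\osc\psi$ and $0<\lm\le1$. If $\sum_{j=i}^n\cP_j(\lm)>3\om+\bar\gm$, then
\[
\sup_{\Om\cap\cQ_{2\rho_n}}|\overline H\psi-\psi(0)|\le\lm+\osc_{\partial\Om\cap\cQ_{2\rho_i}}\psi+\om\Big(\frac{\rho_n}{\rho_i}\Big)^p .
\]
\end{corollary}

Our second result involves dyadic scales and two capacities. Set
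\[
\beta=\frac1{2-p},\qquad\beta'=\frac{\beta}{\beta-1}=\frac1{p-1},\qquad If(x)=\int_{B_2}\frac{f(y)}{|x-y|^{N-p}}\,dy .
\]
The first capacity is a local Riesz capacity of order $p$ and exponent $\beta$:
\[
\cC(E)=\inf\Big\{\int_{B_2}f^\beta dx:\ f\ge0,\ If\ge1\text{ on }E\Big\},\qquad E\subset B_2 .
\]
The second is a version of the parabolic capacity of \cite{KKKP}. For an open set $A\subset\R^{N+1}$, let $\capa_\lm(A)$ be the supremum of $\iint\mu\,dxdt$ over all bounded $\mu\ge0$ that vanish outside $A\cap Q_1$, and for which the solution of $u_t-\Delta_pu=\mu$ in $B_2\times(-1,0)$ with zero initial and lateral values satisfies $u\le\lm$.

We say that an open set $O\subset\R^{N+1}$ is \emph{$(\lm,d)$-light} if
\begin{equation}\label{light}
\capa_\lm\big(O\cap(E\times(-2\tau,-\tau))\big)\le\gm_*\tau^\beta\cC(E)+d
\end{equation}
for all $\tau\ge d$ and all open $E\subset B_2$. The constant $\gm_*=\gm_*(N,p)$ is fixed in Lemma~\ref{L:light}. The left-hand side is the mass that $O$ can inject over $E$ at times close to $-\tau$. The first term on the right is the mass that can leave $E$ in the remaining time. Finally, set
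\begin{align*}
F^\rho&=\{(x,t)\in\overline{Q_1}:\ (\rho x,\rho^pt)\in F\},\\
\delta_\lm(\rho)&=\inf\{d>0:\ F^\rho\text{ has a $(\lm,d)$-light open neighborhood}\}\in[0,1].
\end{align*}

\begin{theorem}\label{T2}
Let $1<p<2$. There are $q_o>q_1>0$, depending only on $N$ and $p$, such that:
\begin{itemize}
\item[(a)] if $\sum_n[\delta_\lm(2^{-n})]^{q_o}=\infty$ for every $\lm>0$, then the origin is regular;
\item[(b)] if $\sum_n[\delta_\lm(2^{-n})]^{q_1}<\infty$ for some $\lm>0$, then the origin is irregular.
\end{itemize}
\end{theorem}

For self-similar sets all the terms are equal, and we get an exact capacitary criterion.

\begin{corollary}
If $F^{1/2}=F^1$, then the origin is regular if and only if $\delta_\lm(1)>0$ for every $\lm>0$.
\end{corollary}

\subsection{Method of the Proof}
The sufficiency of \eqref{wiener} is a short comparison argument. The difficulty is its necessity. One has to bound the potential of $\bigcup F_j$ by the sum of the potentials of the $F_j$, although potentials cannot be added.

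When $p>p_*$, a super-solution that is small at the origin is small in measure on backward cylinders, and the analysis can be restarted at each scale. This fails in the sub-critical range. For instance, if $p<p_*$, then $\min\{\lm,c(|t|/|x|^p)^\beta\}$ is a super-solution for $t<0$ and a suitable $c$. It tends to zero as $t\uparrow0$ for every $x\ne0$, and yet it equals $\lm$ on a backward paraboloid. Large values may therefore be present at all scales, and carry information from one scale to the next. We show that this information is lost once the height is lowered by a fixed factor. There are three steps.

First, if a potential at height $\Lm$ is small at the origin, then the mass it has injected must have drained away. We prove that this forces \eqref{light}.

Second, \eqref{light} implies that the potential $w$ at the lower height $\ep_o\Lm$ satisfies the Hardy inequality
\[
\int w^{2-p}(x,t)|\vp|^p\,dx\le\ep|t|\int|D\vp|^p\,dx
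\]
with a \emph{small} constant $\ep$, at all times not too close to $0$. Here we use the homogeneity of the equation and its invariance under time translations.

Third, we prove an energy estimate for $z^qw^{-e}$, where $z$ is the excess over $w$ of another potential and $e>0$ is small. Together with the Hardy inequality, it makes this quantity decay like a large power of $|t|$. A De Giorgi iteration turns the decay into a pointwise bound. Hence the distant part of $F$ affects the origin only through an additive constant, up to a small error.

\subsection{Novelty and Significance}
For the elliptic $p$-laplacian the Wiener criterion is due to Maz'ya \cite{Mazya} and to Kilpel\"ainen and Mal\'y \cite{KM}. For the heat equation, Landis \cite{Landis} gave a criterion in terms of potentials, and Evans and Gariepy \cite{EG} gave one in terms of capacities. The corresponding problem for the parabolic $p$-laplacian in general domains is recorded as open in \cite{BBGP}, where regularity is characterized by families of barriers.

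In cylinders, lateral regularity for \eqref{eq} is equivalent to elliptic regularity \cite{KL,BBGP}. Quantitative sufficient conditions in cylinders, for more general operators, were proved in \cite{GLL} for $p_*<p<2$. For $p\le p_*$ they were proved by Gianazza and Liao \cite{GL}, with a non-optimal exponent. That paper, which asks for a description valid in the whole singular range, was our starting point.

The closest earlier work is that of Avelin and Parviainen \cite{AP}. For $p>p_*$, $p\ne2$, they characterize regularity in arbitrary domains by a series of potentials of dyadic time slabs, and equivalently by intrinsic capacities. The use of Landis-type series tested at every height is theirs, and our sufficiency arguments follow their scheme. To our knowledge, no Wiener-type criterion for arbitrary domains was available for $p\le p_*$. Theorem~\ref{T1} provides one, with a single proof for all $1<p<2$.

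Some ingredients have known ancestors. The local estimates of \S~\ref{S:local} are variants of those of DiBenedetto and Herrero \cite{DH}, and the time regularization in Lemma~\ref{L:drain} is due to B\'enilan and Crandall \cite{BC}. Capacities like $\cC$ occur in the work of Pierre \cite{Pierre} on fast diffusion, and of Phuc and Verbitsky \cite{PV} on $-\Delta_pu=u^q+\mu$.

The results have three limitations. The shells in Theorem~\ref{T1} are thicker than dyadic ones. The two exponents in Theorem~\ref{T2} do not match. Finally, we treat the prototype equation only.

Preliminary material is collected in \S~\ref{S:prel}. The Hardy inequality is proved in \S~\ref{S:hardy} and the comparison of potentials in \S~\ref{S:memory}. The theorems are proved in \S~\ref{S:T1} and \S~\ref{S:T2}. The Appendix contains what we need about $\cC$.

\section{Preliminaries}\label{S:prel}
\subsection{Super-Parabolic Functions and Perron Solutions}
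A continuous local weak solution of \eqref{eq} is called $p$-parabolic. A function $V$ is \emph{super-parabolic} if it is lower semicontinuous, finite on a dense set, and lies above any $p$-parabolic function in a space-time box whenever it does so on the parabolic boundary of the box. A function $h$ is sub-parabolic if $-h$ is super-parabolic.

The upper Perron solution $\overline H\psi$ is the infimum of the super-parabolic functions that are bounded below and whose lower limit at every boundary point is at least $\psi$. The lower one is $\underline H\psi=-\overline H(-\psi)$. The following facts hold for all $p>1$; see \cite{KL} and \cite[\S\S~2--3]{BBGP}.
\begin{itemize}
\item[(P1)] Let $V$ and $-h$ be super-parabolic and bounded below in a bounded open set $G$. If $\limsup h\le\liminf V$ at all points of $\partial G\cap\{t<T\}$, then $h\le V$ in $G\cap\{t<T\}$.
\item[(P2)] Continuous weak super-solutions are super-parabolic. Let $V$ be super-parabolic in an open set $G'\subset G$. The function equal to $\min\{V,\lm\}$ in $G'$ and to $\lm$ in $G\setminus G'$ is super-parabolic in $G$, provided it is lower semicontinuous.
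\item[(P3)] Perron solutions of bounded data are $p$-parabolic, and $\underline H\psi\le\overline H\psi$. Regularity is a local property, and it may be tested with either Perron solution.
\end{itemize}
By \cite[Chapter~IV]{DB}, there is $\alpha=\alpha(N,p)>0$ such that
\begin{equation}\label{holder}
\osc_{\cQ_r}h\le\gm(r/\rho)^\alpha\quad\text{if $h$ is $p$-parabolic in $\cQ_\rho$, $0\le h\le1$ and $r\le\rho$.}
\end{equation}

Let $K\subset\cQ_R$ be compact. A \emph{majorant of $K$ at height $\lm$} is a super-parabolic function $V:\cQ_R\to[0,\lm]$ that equals $\lm$ on $K$. The \emph{potential} of $K$ is the infimum of its majorants. By (P1) and (P2), in $\cQ_R\setminus K$ it is the upper Perron solution with datum $\lm\chi_K$. Hence it is $p$-parabolic there.

All the notions above are invariant under the scaling $(x,t)\mapsto(rx,r^pt)$, which we use without further comment.

\subsection{Two Auxiliary Problems}
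Let $D$ be a ball and let $g,\mu\ge0$ be bounded. The problem
\begin{equation}\label{aux}
u_t-\Delta_pu=\mu\ \text{ in }D\times(t_0,t_1),\qquad u=0\ \text{ on }\partial D\times(t_0,t_1),\qquad u(t_0)=g
\end{equation}
has a unique weak solution in $C([t_0,t_1];L^2)\cap L^p(t_0,t_1;W^{1,p}_o)$. It is bounded and non-negative. Moreover $u_t\in L^2$ away from $t_0$, and up to $t_0$ if $g=0$; see \cite[Chapter~III]{Brezis}. This justifies all the test functions used below. If $g\in C_o(D)$, then $u$ is continuous on the closed cylinder \cite[Chapter~IV]{DB}. Two solutions satisfy the contraction estimate
\begin{equation}\label{contr}
\|(u_1-u_2)_+(t)\|_1\le\|(g_1-g_2)_+\|_1+\int_{t_0}^t\|(\mu_1-\mu_2)_+\|_1\,ds .
\end{equation}
When $\mu=0$ and $t_0=0$ we write $u(t)=S_tg$.

Next, let $\kappa\ge0$ be bounded, with compact support in $D\times\R$. We denote by $\cU(\kappa,\lm,D)$ the solution of
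\[
u_t-\Delta_pu=\kappa(\lm-u)\quad\text{in }D\times\R
\]
with zero lateral values that vanishes before the support of $\kappa$. By comparison, it takes values in $[0,\lm]$ and increases with $\kappa$. It is a continuous super-solution of \eqref{eq}.

We record a consequence of (P1), applied outside the support of the source:
\begin{equation}\label{below}
\begin{minipage}{0.85\textwidth}
if $u\le\lm$ solves \eqref{aux} with $g=0$, if $V\ge0$ is super-parabolic in the same cylinder, and if $\mu$ has compact support in $\{V>\lm\}$, then $u\le V$.
\end{minipage}
\end{equation}

\begin{lemma}\label{L:kappa}
Let $S$ be compact, $O\supset S$ open, and $\lm>0$. There is a bounded $\kappa_o\ge0$ with compact support in $O$ such that $\cU(\kappa,\lm,D)\ge\lm/2$ on $S$ whenever $\kappa\ge\kappa_o$.
\end{lemma}
\begin{proof}
For $(y,t_o)\in S$ let $\phi=\frac\lm2\big(1-|(x-y)/s|^{p'}-|(t-t_o)/s|^2\big)$. If $s$ is small, all the sets $\{\phi\ge0\}$ lie in one compact set $K\subset O$. On them $\phi_t-\Delta_p\phi\le M\lm/2\le M(\lm-\phi)$ for some constant $M$. Take $\kappa_o=M\chi_K$. Testing with $(\phi-u)_+$ shows that $u=\cU(\kappa,\lm,D)\ge\phi$.
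\end{proof}

\subsection{Local Integral Estimates}\label{S:local}
Consider two functions $u,w$, a constant $c\ge0$, and a cutoff function $\z=\z(x)$ with $0\le\z\le1$. Let $z=(u-w-c)_+$. On the set $\{z\z>0\}$ we write
\[
\mathbf a=\A(Du)-\A(Dw),\quad\Gamma=(|Du|+|Dw|)^{p-2},\quad X=\frac{|Dz|}z,\quad Z=\frac{|D\z|}\z,\quad P=\Gamma X^2,
\]
with $\Gamma=0$ where both gradients vanish. Since $1<p<2$,
\begin{equation}\label{mono}
\mathbf a\cdot Dz\ge\gm^{-1}z^2P,\qquad|\mathbf a|\le\gm z\Gamma X,\qquad\Gamma XZ\le P^{1/p'}(z^{p-2}Z^p)^{1/p}.
\end{equation}
The last inequality follows from $\Gamma\le|Dz|^{p-2}$. Moreover, for $q\ge2$, $m=qp\beta$ and any $C,\tau>0$, Young's inequality gives
\begin{equation}\label{young}
Cz^q\z^m\,z^{p-2}Z^p\le\tau^{-1}z^q\z^m+C^{q\beta}\tau^{q\beta-1}|D\z|^m .
\end{equation}

\begin{lemma}\label{L:diff}
Let $u,w$ solve \eqref{aux} with $t_0=0$, and extend them by zero outside $D$. Let $B$ be any ball, of radius $\ell$, and suppose that the data $g,\mu$ of $u$ and of $w$ coincide for $x\in2B\cap D$. Then for $q\ge2$
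\[
\int_B(u-w)_+^q(x,t)\,dx\le\gm(q)\,\ell^N(t/\ell^p)^{q\beta}.
\]
\end{lemma}
\begin{proof}
Let $\z$ be a standard cutoff between $B$ and $2B$, and take $c=0$. Test the difference of the equations with $z^{q-1}\z^m$. By \eqref{mono} and \eqref{young}, the function $y=\int z^q\z^mdx$ satisfies $y'\le y/\tau+\gm\tau^{q\beta-1}\ell^{N-m}$ and $y(0)=0$. Take $\tau=t$ and integrate.
\end{proof}

\begin{lemma}\label{L:mass}
Let $v\ge0$ be bounded, with $v_t\in L^2$, $Dv\in L^p$ and $v_t-\Delta_pv=\mu\ge0$ in $2B\times(t_0,t_1)$, where $B$ has radius $\ell$. Let $\tau=t_1-t_0$ and $s=p/2$, and let $k^s$ be the mean value of $v^s$ on this cylinder. Then
\begin{align}
\int_{t_0}^{t_1}\!\!\int_B\mu\,dxdt&\le2\int_{2B}v(t_1)\,dx+\gm\tau\ell^{N-p}k^{p-1},\label{mass1}\\
\int_Bv(t_0)\,dx&\le4\int_{2B}v(t_1)\,dx+\gm\ell^N(\tau/\ell^p)^\beta.\label{mass2}
\end{align}
\end{lemma}
\begin{proof}
Define $e>0$ and $m$ by $(1+e)(p-1)=s$ and $m-p=ms$. For $h>0$ let $\phi(v)=1+(1+v/h)^{-e}\in[1,2]$. Test the equation with $\phi(v)\z^m$ on $(t,t_1)$, where $\z$ is a standard cutoff. The term containing $\phi'<0$ absorbs the gradient, and $|\phi'|^{1-p}=\gm h^{p-1}(1+v/h)^s$. Hence
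\[
\int v(t)\z^m+\int_t^{t_1}\!\!\int\mu\z^m\le2\int v(t_1)\z^m+\frac{\gm h^{p-1}}{\ell^p}\int_{t_0}^{t_1}\!\!\int_{2B}\Big(1+\frac vh\Big)^s\z^{ms}.
\]
The choice $h=k$ gives \eqref{mass1}. For \eqref{mass2}, bound the last integrand by $2+v\z^m/h$, choose $h$ with $\gm\tau h^{p-2}\ell^{-p}=\frac12$, and take the supremum over $t$.
\end{proof}

\subsection{A Harnack-type Inequality}
From now on $d_o\in(0,1)$ is a small constant depending on $N$ and $p$. It will be decreased finitely many times.

\begin{lemma}\label{L:harnack}
There is $a=a(N,p)\ge1$ with the following property. If $V\ge0$ is super-parabolic in $\cQ_8$, $d\le d_o$ and $\inf_{\cQ_{d^2}}V<d^a$, then
\[
\int_{B_2}\min\{V(x,-d^2),1\}\,dx\le d .
\]
\end{lemma}
\begin{proof}
Suppose the conclusion fails. Then there is $g\in C_o(B_2)$ with $\int g=d$ and $0\le g\le\min\{V(\cdot,-d^2),1\}$. Let $h$ solve \eqref{aux} in $B_8$ with $\mu=0$ and $h(-d^2)=g$. Then $h\le V$ by (P1), $h\le1$, and $\iint|Dh|^p\le\frac12\int g^2\le d$. Testing with a cutoff between $B_2$ and $B_3$, we obtain
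\[
\int_{B_3}h(t)\,dx\ge d-\gm d^{2/p}d^{1/p'}\ge d/2\qquad\text{for }|t|\le d^2 .
\]

Fix $|t_*|\le d^2/2$. There is $y\in B_3$ with $h(y,t_*)\ge d/\gm$. By \eqref{holder}, $h\ge d/(2\gm)$ on the closure of $(y,t_*)+\cQ_r$, where $r=d^{a_1}$ and $a_1=a_1(N,p)$ is large. Choose $m=m(N,p)$ so large that $\Delta_p|x|^{-m}$ has a positive lower bound in $0<|x|\le5$, and set
\[
\phi=b\,(t-t_*+r^p)^\beta\big(|x-y|^{-m}-5^{-m}\big).
\]
Since $\beta-1=\beta(p-1)$, this is a sub-solution in $\{r<|x-y|<5\}\times(t_*-r^p,t_*+r^p)$ as soon as $b^{2-p}\le r^m/\gm$. It lies below $h$ on the parabolic boundary if $b\le r^md/\gm$. Both conditions hold when $b$ is a large enough power of $d$. Hence $h(\cdot,t_*)\ge d^a$ in $B_4(y)\supset B_1$, for some $a=a(N,p)$. Therefore $V\ge d^a$ in $\cQ_{d^2}$, a contradiction.
\end{proof}

\section{A Hardy Inequality for Potentials}\label{S:hardy}
In this section $D=B_2$. For a bounded function $g\ge0$ on $B_2$ we set
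\[
[g]=\sup\Big\{\frac1{\cC(E)}\int_Eg\,dx:\ E\subset B_2\text{ measurable},\ \cC(E)>0\Big\}.
\]
Sets of zero capacity have zero measure, by \eqref{A2}. The exponent $\theta\in(0,1)$ is the one in \eqref{A1}, and $\sigma=(1-\theta)/2$.

\subsection{Small Super-Solutions Have Light Level Sets}
\begin{lemma}\label{L:light}
There is $\gm_*=\gm_*(N,p)$ such that, under the assumptions of Lemma~\ref{L:harnack}, the set $\{V>\lm\}$ is $(\lm,d^{(p-1)/2})$-light for every $0<\lm\le1$.
\end{lemma}
\begin{proof}
Let $\tau\ge d^{(p-1)/2}$. Let $\mu$ be a competitor for the capacity in \eqref{light}, and let $v\le\lm$ be the corresponding solution, extended by zero. By exhaustion and \eqref{contr}, we may assume that $\mu$ has compact support in $\{V>\lm\}$. Put $t_0=-2\tau$ and $t_1=-d^2$. By \eqref{below} and Lemma~\ref{L:harnack}, $\|v(t_1)\|_{\beta'}\le d^{p-1}$.

Let $\nu=\int\mu\,dt$ and $M=\int\nu\,dx$, and let $\bar v(x)$ be the mean of $v(x,\cdot)$ over $(t_0,t_1)$. Then $\|\bar v\|_1\le M$ by \eqref{contr}. If $\ell\le\frac13$ and $B_\ell(x)$ meets $B_1$, then $B_{2\ell}(x)\subset B_2$. So \eqref{mass1} and Jensen's inequality give, for all $x$,
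\[
\sup_{\ell\le1/3}\ell^{p-N}\int_{B_\ell(x)}\nu\le\gm\,\cM(v(t_1))(x)+\gm\tau\big(\cM(\bar v^s)(x)\big)^{\frac{p-1}s},
\]
where $\cM$ is the Hardy--Littlewood maximal operator. It is bounded on $L^{\beta'}$ and on $L^{1/s}$. Hence, by \eqref{A5},
\[
\|I\nu\|_{L^{\beta'}(B_2)}\le\gm\big(d^{p-1}+\tau M^{p-1}\big).
\]
If $If\ge1$ on $E$, then $M\le\int\nu\,If=\int f\,I\nu$. Therefore
\[
M\le\gm\,\cC(E)^{2-p}\big(d^{p-1}+\tau M^{p-1}\big).
\]
Since $\cC(E)\le\gm$, Young's inequality yields $M\le\gm_*\tau^\beta\cC(E)+\gm d^{p-1}$. Finally, $\gm d^{p-1}\le d^{(p-1)/2}$ for $d\le d_o$.
\end{proof}

\subsection{Localization and Loss of Mass}
\begin{lemma}\label{L:hull}
There is $s_o=s_o(N,p)\in(0,1)$ with the following property. Let $u$ solve \eqref{aux} with $t_0=0$, let $E\subset B_2$ be measurable with $\cC(E)>0$, and let $0<s\le s_o$. Then there is an open set $G\subset B_2$ such that $\cC(G)\le2s^{-\beta}\cC(E)$ and
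\begin{equation}\label{hull}
\int_Eu(t)\,dx\le\|S_t(g\chi_G)\|_1+\int_0^t\!\!\int_G\mu+\gm s^\sigma t^\beta\cC(E).
\end{equation}
\end{lemma}
\begin{proof}
Take $f\ge0$, vanishing outside $B_2$, with $If\ge1$ on $E$ and $\int f^\beta\le2\cC(E)$. The set $G'=\{If>s\}\subset\R^N$ is open, bounded, and contains $E$. Put $G=G'\cap B_2$. The function $f/s$ gives the bound on $\cC(G)$.

Cover $G'$ by Whitney balls $B^i$ of radii $\ell_i$. Thus the balls $2B^i\subset G'$ have bounded overlap, and there are points $y_i\notin G'$ within distance $\gm\ell_i$ of $B^i$. Comparing kernels, we find
\[
\sup_{B^i}I(f\chi_{\R^N\setminus2B^i})+\ell_i^{-N}\int_{B^i}I(f\chi_{2B^i})\,dx\le\gm\,If(y_i)\le\gm s .
\]
If $s_o$ is small, then $I(f\chi_{2B^i})\ge\frac12$ on $E\cap B^i$. By the last display and \eqref{A1}, the density $e_i=\ell_i^{-N}|E\cap B^i|$ satisfies
\[
e_i\le\gm s,\qquad e_i^\theta\,\ell_i^{N-p\beta}\le\gm\int_{2B^i}f^\beta dx .
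\]

Let $w$ solve \eqref{aux} with data $g\chi_G$ and $\mu\chi_G$. Apply H\"older's inequality and Lemma~\ref{L:diff} with $q=1/\sigma$. Since $1-\sigma=\theta+\sigma$,
\[
\int_{E\cap B^i}(u-w)_+(t)\,dx\le\gm e_i^{1-\sigma}\ell_i^{N-p\beta}t^\beta\le\gm s^\sigma t^\beta\int_{2B^i}f^\beta dx .
\]
Now sum over $i$, and bound $\|w(t)\|_1$ by means of \eqref{contr}.
\end{proof}

\begin{lemma}\label{L:drain}
There is $c=c(N,p)>0$ such that, if $[g]\le\ep t^\beta$ with $0<\ep\le c$, then
\[
\|S_tg\|_1\le\exp(-\ep^{-c})\|g\|_1 .
\]
\end{lemma}
\begin{proof}
We first show that there is $\ep_1=\ep_1(N,p)>0$ such that
\begin{equation}\label{half}
[S_{t'}g]\le\ep_1\tau^\beta\ \text{ for all }t'\in(0,\tau)\quad\Longrightarrow\quad\|S_\tau g\|_1\le\tfrac12\|g\|_1 .
\end{equation}
Let $u(t')=S_{t'}g$. By homogeneity, $S_{bt'}g=b^\beta S_{t'}(b^{-\beta}g)$. Hence \eqref{contr} gives $\|u(bt')-u(t')\|_1\le2(b^\beta-1)\|g\|_1$ for $b>1$. Letting $b\downarrow1$, we find a time $t'\in(\tau/2,\tau)$ at which $\Delta_pu=u_t\in L^2$ and $\|u_t\|_1\le4\beta\|g\|_1/\tau$.

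We work at this time. Put $M=16\beta/\tau$, and let $\phi\in W^{1,p}_o(B_2)$ solve $-\Delta_p\phi=Mu$. Test the difference of the two elliptic equations with $\min\{(u-\phi)_+/h,1\}$ and let $h\to0$. By monotonicity,
\[
M\int_{\{u>\phi\}}u\,dx\le\|u_t\|_1 .
\]
Using \eqref{A4} and $\beta(\beta'-1)=\beta'$, we get
\[
\|u\|_1\le\|\phi\|_1+\tfrac14\|g\|_1\le\gm\ep_1^{\beta'-1}\|u\|_1+\tfrac14\|g\|_1 .
\]
Since $\|u\|_1$ does not increase in time, \eqref{half} follows for small $\ep_1$.

Now let $[g]\le\ep t^\beta$. Apply \eqref{hull} with $\mu=0$ and $s=\ep^{1/(\sigma+\beta)}$. Since $\|S_{t'}(g\chi_G)\|_1\le[g]\cC(G)$, we obtain
\[
[S_{t'}g]\le\gm\ep^{\sigma/(\sigma+\beta)}t^\beta\qquad\text{for all }t'\le t .
\]
Let $n$ be the largest integer with $\gm\ep^{\sigma/(\sigma+\beta)}\le\ep_1n^{-\beta}$. Then \eqref{half} applies on each of $n$ consecutive intervals of length $t/n$. Thus $\|S_tg\|_1\le2^{-n}\|g\|_1$, and $n$ grows like a negative power of $\ep$.
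\end{proof}

\subsection{Lowering the Height}
\begin{lemma}\label{L:height}
Let $0<\lm\le\Lm$, $w=\cU(\kappa,\lm,B_2)$ and $v=\cU(\kappa,\Lm,B_2)$. Let $\mu_w=\kappa(\lm-w)$ and $\mu_v=\kappa(\Lm-v)$. Then
\[
\iint\mu_w\le\gm(\lm/\Lm)^{p-1}\iint\mu_v .
\]
\end{lemma}
\begin{proof}
We integrate up to a time $T$ beyond the support of $\kappa$. Put $A=\lm\iint\mu_w$, $B=\Lm\iint\mu_v$ and $\ep=\lm/\Lm$. The energy identity gives $\frac12\int w^2(T)+\iint|Dw|^p\le A$, and likewise for $v$ and $B$. Testing each equation with the other solution, we get
\[
\iint v\mu_w\le\int vw(T)+\iint\big(\A(Dw)\cdot Dv+\A(Dv)\cdot Dw\big).
\]
Moreover $(\Lm-v)\mu_w=(\lm-w)\mu_v\le\lm\mu_v$. Adding the two bounds,
\[
A/\ep\le\ep B+2\sqrt{AB}+A^{1/p'}B^{1/p}+A^{1/p}B^{1/p'}.
\]
One of the four terms on the right is at least $A/(4\ep)$. In each case $A\le\gm\ep^pB$.
\end{proof}

\begin{proposition}\label{P:hardy}
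Let $c_1=\sigma/\beta$. For every $\ep'>0$ there are $\ep_o,d_1\in(0,1)$, depending only on $N,p,\ep'$, with the following property. Let $0<\Lm\le1$, $d\le d_1$, and let $\kappa$ vanish outside $O\cap Q_1$, where $O$ is $(\Lm,d)$-light. Then $w=\cU(\kappa,\ep_o\Lm,B_2)$ satisfies
\begin{equation}\label{hardy}
\int w^{2-p}(x,t)|\vp|^p\,dx\le\ep'|t|\int|D\vp|^p\,dx\qquad\text{for all }\vp\in W^{1,p}_o(B_2),\ \ t\le-d^{c_1}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{A3}, it suffices to prove that
\[
[w(-\tau)]\le\ep\tau^\beta\qquad\text{for }\tau\ge d^{c_1},
\]
where $\ep$ is a sufficiently small fixed number. This is clear for $\tau\ge1$, where $w=0$. So we may assume it at $2\tau$ and prove it at $\tau$. Note that $\tau\ge d$. Write $\lm=\ep_o\Lm$.

Fix $E$ with $\cC(E)>0$. Apply Lemma~\ref{L:hull} on the interval $(-2\tau,-\tau)$, with $g=w(-2\tau)$, $\mu=\kappa(\lm-w)$, and with $s$ defined by $\gm s^\sigma=\ep/4$. We bound the first two terms in \eqref{hull}.

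Since $[g\chi_G]\le2^\beta\ep\tau^\beta$, Lemma~\ref{L:drain} gives
\[
\|S_\tau(g\chi_G)\|_1\le\exp\big(-(2^\beta\ep)^{-c}\big)\,2^{\beta+1}\ep s^{-\beta}\tau^\beta\cC(E)\le\tfrac\ep4\tau^\beta\cC(E).
\]
The last step holds for small $\ep$, because $s$ is a constant times a power of $\ep$.

Next, let $\kappa'$ be the restriction of $\kappa$ to $G\times(-2\tau,-\tau)$, and let $w'=\cU(\kappa',\lm,B_2)\le w$. The source of $\cU(\kappa',\Lm,B_2)$ is a competitor for $\capa_\Lm$ in \eqref{light}. So Lemma~\ref{L:height} gives
\[
\int_{-2\tau}^{-\tau}\!\int_G\mu\le\iint\kappa'(\lm-w')\le\gm\ep_o^{p-1}\big(2\gm_*s^{-\beta}\tau^\beta\cC(E)+d\big)\le\tfrac\ep4\tau^\beta\cC(E)+d,
\]
provided $\ep_o$ is small. Altogether,
\[
\int_Ew(-\tau)\,dx\le\tfrac34\ep\tau^\beta\cC(E)+d .
\]

If $4d\le\ep\tau^\beta\cC(E)$, this is the required bound. Otherwise we use $w\le1$ and \eqref{A2}:
\[
\int_Ew(-\tau)\,dx\le|E|\le\gm\Big(\frac{4d}{\ep\tau^\beta}\Big)^{\frac1\theta-1}\cC(E).
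\]
This is at most $\ep\tau^\beta\cC(E)$ when $\gm d^{2\sigma}\le\ep\tau^\beta$. Since $\tau^\beta\ge d^\sigma$, that holds for small $d_1$.
\end{proof}

\section{Comparison of Two Potentials}\label{S:memory}
We call $(u,w)$ an \emph{admissible pair} in $Q_\rho$ if the following conditions hold:
\begin{itemize}
\item $u,w:Q_\rho\to[0,1]$ are continuous, with time derivatives in $L^2$ and gradients in $L^p$;
\item $\mu_u=u_t-\Delta_pu$ and $\mu_w=w_t-\Delta_pw$ are bounded and non-negative;
\item $\mu_u\le\mu_w$ almost everywhere on $\{u>w\}$.
\end{itemize}
For such a pair, and for $c\ge0$ and $0<k\le\frac12$, we let
\begin{equation}\label{zW}
z=(u-w-c)_+,\qquad W=u+k\ \text{ or }\ W=w+k,\qquad\text{and we assume }z\le W .
\end{equation}

\subsection{A Weighted Energy Estimate}
\begin{lemma}\label{L:energy}
For $q\ge2$ there are $e\in(0,1)$ and $\gm$, depending only on $N,p,q$, with the following property. Assume \eqref{zW}, let $\z\in C^1_o(B_\rho)$ with $0\le\z\le1$, and set
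\[
m=qp\beta,\qquad\Phi=z^qW^{-e}\z^m,\qquad\Psi=(W^{p-2}\Phi)^{1/p}.
\]
Then for almost every $t$ and every $\tau>0$,
\begin{equation}\label{energy}
\frac d{dt}\int\Phi\,dx+\frac1\gm\int|D\Psi|^pdx\le\frac1\tau\int\Phi\,dx+\frac\gm k\tau^{q\beta-1}\int_{\{z>0\}}|D\z|^mdx .
\end{equation}
\end{lemma}
\begin{proof}
We use the notation of \S~\ref{S:local}, together with $Y=|DW|/W$ and $S=W^{p-2}Y^p$. We have
\[
\Phi_t=\frac{q\Phi}z(u-w)_t-\frac{e\Phi}WW_t .
\]
Test the difference of the two equations with $q\Phi/z$, and the equation of $W$ with $e\Phi/W$. The source terms have the favorable sign. By \eqref{mono}, $\frac d{dt}\int\Phi\le\int\Phi R$, where
\[
R=-\gm^{-1}P-eS+\gm e\big(\Gamma XY+W^{p-2}Y^{p-1}X\big)+\gm\big(\Gamma XZ+W^{p-2}Y^{p-1}Z\big)
\]
and $\gm$ does not depend on $e$.

Since $|DW|\le|Du|+|Dw|\le2|DW|+|Dz|$ and $z\le W$, we have
\[
\Gamma XY\le\sqrt{PS},\qquad P\ge\tfrac12W^{p-2}(X+Y)^{p-2}X^2 .
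\]
Let $0<h\le1$. Distinguishing the cases $X\le hY$ and $X>hY$, we deduce
\[
W^{p-2}Y^{p-1}X\le hS+\gm(h)P,\qquad W^{p-2}X^p\le\gm(P+S).
\]
Hence the third term of $R$ is at most $\frac e2S+\gm eP$. We fix $e$ so small that $\gm eP$ is absorbed by half of the first term.

To the last term of $R$ we apply \eqref{mono}, Young's inequality and $W^{p-2}\le z^{p-2}$. This gives
\[
R\le-\gm^{-1}(P+S)+\gm z^{p-2}Z^p .
\]
On the other hand,
\[
|D\Psi|^p\le\gm\Phi W^{p-2}(X+Y+Z)^p\le\gm\Phi\big(P+S+z^{p-2}Z^p\big).
\]
We conclude by \eqref{young} and $W^{-e}\le1/k$.
\end{proof}

\subsection{From the Hardy Inequality to a Pointwise Bound}
\begin{lemma}\label{L:decay}
There are $\ep_*>0$ and $b>1$, depending only on $N$ and $p$, with the following property. Let $(u,w)$ be admissible in $Q_1$, and assume \eqref{zW}. Suppose that, for every $t\in(-k,-k^{pb})$,
\begin{equation}\label{hardyW}
\int W^{2-p}|\vp|^pdx\le\ep_*|t|\int|D\vp|^pdx
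\end{equation}
for all $\vp\in W^{1,p}_o(B_{1/2})$ that vanish where $z(\cdot,t)=0$. Then $z\le k/2$ in $Q_{k^b}$.
\end{lemma}
\begin{proof}
\emph{Step 1: a measure estimate.} Let $M=1+N/p$, and fix $q\ge2$ with $q\beta\ge M+1$. Let $\z$ be a cutoff between $B_{1/4}$ and $B_{1/2}$, and put $y(t)=\int\Phi\,dx$. Write $r=k^b$ and $\tau_1=(2r)^p$. For large $b$ we have $\tau_1<k$ and $2r\le\frac14$.

For $-k<t<-\tau_1$, inequality \eqref{hardyW} with $\vp=\Psi$ reads $y\le\ep_*|t|\int|D\Psi|^p$. Take $\tau=|t|$ in \eqref{energy}. If $\ep_*$ is small, we obtain
\[
y'\le-\frac M{|t|}\,y+\frac\gm k|t|^M,\qquad\text{that is,}\qquad\big(|t|^{-M}y\big)'\le\frac\gm k .
\]
Since $y(-k)\le\gm/k$, it follows that $y(-\tau_1)\le\gm k^{-1-M}\tau_1^M$. By \eqref{energy} with $\tau=\tau_1$ and Gronwall's lemma, the same bound holds on $[-\tau_1,0]$, with a larger $\gm$. As $W\le2$, we get
\begin{equation}\label{measure}
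|\{z>k/4\}\cap Q_{2r}|\le\gm k^{-q-1-M}\tau_1\,|Q_{2r}| .
\end{equation}

\emph{Step 2: iteration.} Rescale $Q_{2r}$ to $Q_2$, and put
\[
r_n=1+2^{-n},\qquad z_n=\big(z-\tfrac k2+\tfrac k{2^{n+2}}\big)_+,\qquad A_n=\{z_n>0\}\cap Q_{r_n}.
\]
Apply \eqref{energy} to $z_n$, with $q=2$, $\tau=1$, and a cutoff between $B_{r_{n+1}}$ and $B_{r_n}$. Multiply by a cutoff in time and integrate. Since $\Psi^p\le\Phi/k$ and $\Phi\le k^{-1}\chi_{\{z_n>0\}}$, we get
\[
\sup_{-r_{n+1}^p<t<0}\int\Psi^pdx+\int_{-r_{n+1}^p}^0\int|D\Psi|^pdxdt\le\gm^{n+1}k^{-2}|A_n| .
\]
On $A_{n+1}$ we have $\Psi^p\ge k^24^{-n}/\gm$. The Sobolev inequality
\[
\iint\Psi^{p(1+\frac pN)}\le\gm\Big(\sup_t\int\Psi^p\Big)^{\frac pN}\iint|D\Psi|^p
\]
then yields $|A_{n+1}|\le\big(\gm^{n+1}k^{-4}|A_n|\big)^{1+p/N}$. Hence $|A_n|\to0$, provided that $|A_0|\le k^{4(N+p)/p}/\gm$. Since $k\le\frac12$ and $\tau_1=2^pk^{pb}$, this follows from \eqref{measure} when $b$ is large.
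\end{proof}

From now on, $\ep_o$ is the constant of Proposition~\ref{P:hardy} for $\ep'=\ep_*/2$, and we take $d_o\le d_1$.

\begin{proposition}\label{P:local}
Let $0<\Lm\le1$ and $d\le d_o$. Let $\kappa$ vanish outside $O\cap Q_1$, where $O$ is $(\Lm,d)$-light, and let $w=\cU(\kappa,\ep_o\Lm,B_2)$. Suppose that $(u,w)$ is admissible in $Q_1$, and that $\int_{B_1}u(t_1)\,dx\le d$ for some $t_1\in[-d,0]$. Then
\[
u(0)\le w(0)+\gm\exp\big(-\gm^{-1}\sqrt{\ln(1/d)}\big).
\]
\end{proposition}
\begin{proof}
Let $c_2=\min\{c_1,(\beta+N/p)^{-1}\}$. We claim that, if $-1<t\le-d^{c_2}$ and $B_{2\ell}(y)\subset B_1$, then
\begin{equation}\label{morrey}
\frac1{|B_\ell|}\int_{B_\ell(y)}u(t)\,dx\le\gm_1(|t|/\ell^p)^\beta,\qquad\gm_1=\gm_1(N,p).
\end{equation}
For $\ell^p\le|t|$ this holds because $u\le1$. For $\ell^p>|t|$ it follows from \eqref{mass2}, because then $\ell^N(|t|/\ell^p)^\beta\ge|t|^{\beta+N/p}\ge d$.

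Let $\nu\in(0,\frac12)$ be a constant to be chosen. Suppose that $u\le w+\eta$ in $Q_r$, for some $\eta,r\in(0,1]$. Put
\[
k=\nu\eta,\qquad z=(u-w-\eta+k)_+,\qquad W=w+k .
\]
Then $z\le k\le W$ in $Q_r$. Assume also that $(k^br)^p\ge d^{c_2}$. We verify the rescaled form of \eqref{hardyW}.

Let $-kr^p<t<-(k^br)^p$, and define $\ell$ by $\gm_1(|t|/\ell^p)^\beta=\eta/4$. Then $\ell^p=\gm|t|\eta^{p-2}\le\gm\nu r^p$, so that $\ell\le r/8$ for small $\nu$. Where $z>0$ we have $u>\eta/2$. By \eqref{morrey}, $z(\cdot,t)$ therefore vanishes on at least half of each ball $B_\ell(y)$ with $y\in B_{r/2}$.

Let $\vp\in W^{1,p}_o(B_{r/2})$ vanish where $z(\cdot,t)=0$. Cover $B_{r/2}$ by such balls, with bounded overlap, and apply Poincar\'e's inequality on each. We obtain
\[
k^{2-p}\int|\vp|^p\le\gm k^{2-p}\ell^p\int|D\vp|^p\le\gm\nu^{2-p}|t|\int|D\vp|^p .
\]
We fix $\nu=\nu(N,p)$ so small that, in addition, $\gm\nu^{2-p}\le\ep_*/2$. Adding \eqref{hardy}, we obtain \eqref{hardyW}. Lemma~\ref{L:decay} now gives
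\[
u\le w+(1-\nu/2)\eta\qquad\text{in }Q_{k^br}.
\]

We iterate this, starting from $\eta=r=1$. After $n$ steps we have $\eta=(1-\nu/2)^n$ and $r\ge\exp(-\gm n^2)$. So $n$ steps are possible as long as $\gm n^2\le\ln(1/d)$, which proves the estimate.
\end{proof}

\section{Proof of Theorem~\ref{T1} and Corollary~\ref{C1}}\label{S:T1}
\subsection{Two Tests for Regularity}
\begin{lemma}\label{L:reg}
Let $\psi\in C(\partial\Om)$, $\om=\osc\psi>0$, $\lm>0$ and $0<\rho\le R$. Suppose that every majorant of $K=F\cap\overline{Q_{R/2}}$ at height $\om$ in $\cQ_R$ is at least $\om-\lm$ in $\cQ_\rho$. Then
\[
|\overline H\psi-\psi(0)|\le\lm+\osc_{\partial\Om\cap\cQ_R}\psi+\om(\rho/R)^p\qquad\text{in }\Om\cap\cQ_\rho .
\]
\end{lemma}
\begin{proof}
The potential $u$ of $K$ is $p$-parabolic in $\Om\cap\cQ_R$, and $u\ge\om-\lm$ in $\cQ_\rho$. For large $M$ it lies below the super-solution $M\min\{R-|x|,t+R^p\}$. So it tends to zero on the parabolic boundary of $\cQ_R$.

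Let $V=\min\{\om,\ \om-u+\om t_+/R^p\}$ in $\Om\cap\cQ_R$, and $V=\om$ in the rest of $\Om$. Then $V\ge0$ is super-parabolic by (P2), and it tends to $\om$ on $\partial\Om\setminus\cQ_R$. With $\om'=\osc_{\partial\Om\cap\cQ_R}\psi$, the definition of Perron solutions gives
\[
\psi(0)-\om'-V\le\underline H\psi\le\overline H\psi\le\psi(0)+\om'+V .\qedhere
\]
\end{proof}

\begin{lemma}\label{L:irr}
Let $r_i\downarrow0$ and $\lm>0$, and set $S_i=F\cap\{t\le0,\ r_{i+1}\le\|\xi\|\le r_i\}$. For $i\ge J$, let $\kappa_i$ be given by Lemma~\ref{L:kappa} for $S_i$ and $\lm$, with support in $\cQ_{2r_i}$. Let $D\supset B_{2r_J}$ be a ball, and put
\[
U_n=\cU\Big(\sum_{J\le i<n}\kappa_i,\ \lm,\ D\Big).
\]
If $U_n(0)\le\lm/8$ for all $n$, then the origin is irregular.
\end{lemma}
\begin{proof}
Put $\tau_n=(2r_n)^p$. The function $U=\lim U_n$ coincides with $U_n$ for $t\le-\tau_n$. So it is a continuous super-solution for $t<0$. Moreover $U\ge\lm/2$ on $S_i$ for all $i\ge J$.

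Suppose that $U\ge\lm/4$ in $B_\rho\times(-\rho^p,0)$ for some $\rho>0$. For a suitable $M=M(N,p,\lm,\rho)>0$, the function
\[
\tfrac\lm4\big(1-|x/\rho|^{p'}\big)-M(t+\tau_n)
\]
solves \eqref{eq}. For large $n$ it lies below $U_n$ in $B_\rho$ for $t\ge-\tau_n$, by comparison. Hence $U_n(0)\ge\lm/4-M\tau_n$, which is a contradiction. Thus there are points $\xi_n\to0$, with negative times, such that $U(\xi_n)<\lm/4$. For large $n$ they belong to $\Om$.

In $\Om'=\Om\cap\cQ_{r_J}$ consider the datum $\psi=\frac\lm2(1-\|\xi\|/r_J)$. We have $\psi\le U$ on $\partial\Om'\cap\{t<0\}$. By (P1), $\underline H\psi(\xi_n)\le U(\xi_n)<\psi(0)/2$. So the origin is irregular for $\Om'$, and by (P3) also for $\Om$.
\end{proof}

\subsection{Sufficiency}
Let $\psi,\om,\lm,i,n$ be as in Corollary~\ref{C1}. We may assume $\om>0$. Let $V$ be a majorant of $F\cap\overline{Q_{\rho_i}}$ at height $\om$ in $\cQ_{2\rho_i}$, and put $m_j=\inf_{\cQ_{2\rho_j}}V$.

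Suppose that $m_n\le\om-\lm$. For $i\le j\le n$, the function $V-m_j$ lies above the potential of $F_j$ at height $\lm$ in $\cQ_{2\rho_j}$. That potential is $p$-parabolic in $\cQ_{\rho_{j+2}}$, so \eqref{holder} gives
\[
m_{j+3}-m_j\ge\cP_j(\lm)-\gm(\rho_{j+3}/\rho_{j+2})^\alpha .
\]
By \eqref{radii}, the errors have a finite sum $\bar\gm$. Adding the inequalities, we get $\sum_{j=i}^n\cP_j(\lm)\le3\om+\bar\gm$, contrary to the hypothesis. Hence $m_n>\om-\lm$, and Lemma~\ref{L:reg} proves Corollary~\ref{C1}.

If \eqref{wiener} holds, we may take $\lm$ small, then $i$ large, then $n$ large. So the origin is regular.

\subsection{Necessity}
Suppose that the series converges at some height. By monotonicity we may assume that this height is $3\Lm\le1$. Put $\lm=\ep_o\Lm$. For each $j$ choose a majorant $V_j$ of $F_j$ at height $3\Lm$ in $\cQ_{2\rho_j}$, with
\[
V_j(0)\le\cP_j(3\Lm)+2^{-j}.
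\]
With $a$ as in Lemma~\ref{L:harnack}, let
\[
n_j=\ln(\rho_j/\rho_{j+1}),\qquad d_j=n_j^{-1/(2a)}.
\]
Let $\eta_j$ be the error term in Proposition~\ref{P:local} for $d=d_j^{(p-1)/2}$. By \eqref{radii}, $\eta_j\le\gm\exp(-(\ln j)^{3/2}/\gm)$ for large $j$, and so $\sum\eta_j<\infty$. Fix $J$ so large that
\begin{equation}\label{tail}
\sum_{j\ge J-1}\big(V_j(0)+\eta_j\big)\le\lm/8,
\end{equation}
and so that all the requirements ``$j$ large'' below are met for $j\ge J-1$.

We use Lemma~\ref{L:irr} with $r_i=\rho_i$ and $D=B_{2\rho_{J-1}}$. Since $S_i\subset F_{i-1}\cap F_i$, for $i\ge J$ we may choose $\kappa_i$ with support in the open set
\[
\{V_{i-1}>2\Lm\}\cap\{V_i>2\Lm\}\cap\{\rho_{i+1}/2<\|\xi\|<2\rho_i\}.
\]
We put $\kappa_i=0$ for $i<J$, so that $U_J=0$. We claim that
\begin{equation}\label{recursion}
U_{j+2}(0)\le U_{j+1}(0)+V_j(0)+\eta_j\qquad\text{for all }j\ge J-1 .
\end{equation}
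By \eqref{tail} and Lemma~\ref{L:irr}, this implies that the origin is irregular.

\emph{Choice of a scale.} Fix $j$. Write $d=d_j$, $R_i=\rho_j(d^2/8)^i$ and $L=\lfloor3d^{-a}\rfloor$. Since $L\le3\sqrt{n_j}$, we have $R_{L+1}\ge2\rho_{j+1}$ for large $j$. The numbers
\[
\inf_{\cQ_{R_i}}U_{j+1}+\inf_{\cQ_{R_i}}V_j
\]
increase with $i$ and lie in $[0,2]$. So there is $1\le i\le L$ such that both infima increase by less than $d^a$ from $R_i$ to $R_{i+1}$. Put $r=R_i/8$, so that $R_{i+1}=d^2r$, and let
\[
l=\inf_{\cQ_{8r}}U_{j+1}\le U_{j+1}(0),\qquad l'=\inf_{\cQ_{8r}}V_j\le\Lm .
\]
After rescaling by $r$, both $U_{j+1}-l$ and $V_j-l'$ satisfy the assumptions of Lemma~\ref{L:harnack}.

\emph{The pair.} In $Q_r$ the functions $\kappa_1,\dots,\kappa_{j-1}$ vanish. Define
\[
\kappa=(\kappa_j+\kappa_{j+1})\chi_{Q_r},\qquad w=\cU(\kappa,\lm,B_{2r}),\qquad u=U_{j+2}-l .
\]
We check the assumptions of Proposition~\ref{P:local}, after rescaling by $r$ and with $d^{(p-1)/2}$ in place of $d$.
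\begin{itemize}
\item In $Q_r$ we have $u\ge U_{j+1}-l\ge0$. On $\{u>w\}$ we have $\mu_u=\kappa(\lm-l-u)\le\kappa(\lm-w)=\mu_w$. So the pair is admissible.
\item The support of $\kappa$ lies in $\{V_j-l'>\Lm\}$. The rescaled set is $(\Lm,d^{(p-1)/2})$-light, by Lemma~\ref{L:light}.
\item At the time $-d^2r^p\le-(2\rho_{j+1})^p$, the functions $U_{j+2}$ and $U_{j+1}$ coincide. So Lemma~\ref{L:harnack} gives $\int_{B_r}u(x,-d^2r^p)\,dx\le d\,r^N$.
\end{itemize}
Hence $U_{j+2}(0)\le l+w(0)+\eta_j$. Finally, $w\le V_j$ by \eqref{below}. This proves \eqref{recursion} and completes the proof of Theorem~\ref{T1}.\qed

\section{Proof of Theorem~\ref{T2}}\label{S:T2}
We write $r_n=2^{-n}$. The quantity $\delta_\lm$ increases with $\lm$, so only heights $\lm\le1$ matter.

\subsection{The Sufficient Condition}
Take $q_o=2(a+2)/(p-1)$, and fix $\om,R>0$ and $0<\lm\le1$. Let $V$ be a majorant of $F\cap\overline{Q_{R/2}}$ at height $\om$ in $\cQ_R$, and put $m(\rho)=\inf_{\cQ_\rho}V$.

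For $d\le d_o$ let
\[
\mathcal N(d)=\{n:\ 8r_n\le R,\ \delta_\lm(r_n)>d^{(p-1)/2}\}.
\]
If $n\in\mathcal N(d)$ and $m(8r_n)<\om-\lm$, then $\{V-m(8r_n)>\lm\}$ is an open neighborhood of $F\cap\overline{Q_{r_n}}$. Its rescaled version cannot be $(\lm,d^{(p-1)/2})$-light. Lemma~\ref{L:light} then gives
\begin{equation}\label{gain}
m(d^2r_n)\ge m(8r_n)+d^a .
\end{equation}

If $d^{a+1}\#\mathcal N(d)$ were bounded for $d\le d_o$, the series $\sum[\delta_\lm(r_n)]^{q_o}$ would converge. Hence it is unbounded. Since $\log_2(8/d^2)\le\gm/d$, for some $d$ we can select finitely many indices $n_1<n_2<\dots<n_L$ in $\mathcal N(d)$ with
\[
L>\om d^{-a},\qquad 8r_{n_{i+1}}\le d^2r_{n_i}.
\]
This selection does not depend on $V$. As $0\le V\le\om$, inequality \eqref{gain} cannot hold for all of these indices. Therefore $m(8r_{n_L})\ge\om-\lm$.

Now apply Lemma~\ref{L:reg} with any $\rho\le8r_{n_L}$, and let $\rho\to0$. Since $\lm$ and $R$ are arbitrary, the origin is regular.

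\subsection{The Necessary Condition}
Take $q_1=c_1/(pb)<1$. Suppose that $\sum[\delta_\Lm(r_n)]^{q_1}<\infty$ for some $\Lm\le1$. Put $\lm=\ep_o\Lm$ and $d_n=\delta_\Lm(r_n)+2^{-n}$. Choose open sets $O_n\supset F\cap\overline{Q_{r_n}}$ that are $(\Lm,d_n)$-light after rescaling by $r_n$.

We use Lemma~\ref{L:irr} with $J$ large and $D=B_{2r_{J-1}}$. We choose $\kappa_i$ with support in the following open neighborhood of $S_i$:
\[
\{r_{i+2}<\|\xi\|<2r_i\}\cap\bigcap_{n\le i+1}\Big(O_n\cup\big(\R^{N+1}\setminus\overline{Q_{r_n}}\big)\Big).
\]
Fix $L>J$, and put
\[
\kappa=\sum_{J\le i<L}\kappa_i,\qquad w_n=\cU(\kappa\chi_{Q_{r_n}},\lm,B_{2r_n}),\quad n\ge J-1 .
\]
Then $w_{J-1}(0)=U_L(0)$, and $w_n=0$ for $n>L$. Moreover $\kappa\chi_{Q_{r_n}}$ vanishes outside $O_n$. By Proposition~\ref{P:hardy}, $w_n$ satisfies the Hardy inequality with constant $\frac12\ep_*|t|$ for $t\le-d_n^{c_1}r_n^p$.

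The pair $(w_n,w_{n+1})$ is admissible in $Q_{r_{n+1}}$. Define $k$ by $k^{pb}=2^pd_n^{c_1}$; then $k\le\frac12$ if $J$ is large. Let
\[
z=(w_n-w_{n+1}-k)_+,\qquad W=w_n+k\ge z .
\]
Where $z>0$ we have $W\le2w_n$. So \eqref{hardyW} holds after rescaling by $r_{n+1}$, and Lemma~\ref{L:decay} gives
\[
w_n(0)\le w_{n+1}(0)+2k\le w_{n+1}(0)+\gm d_n^{q_1}.
\]
Summing over $n$, we obtain $U_L(0)\le\gm\sum_{n\ge J-1}d_n^{q_1}$. This is at most $\lm/8$ if $J$ is large, uniformly in $L$. By Lemma~\ref{L:irr}, the origin is irregular.\qed

\appendix
\section{Riesz Capacity and Potentials}
Throughout, $f,g,\nu\ge0$ vanish outside $B_2$. Recall that $p<2\le N$.

\medskip\noindent\emph{Capacity and volume.}
The kernel of $I$ lies in $L^r_{\rm loc}$ for some $r>1$. By Young's convolution inequality, $I$ maps $L^\beta$ locally into $L^{\beta/\theta}$ for some $\theta=\theta(N,p)\in(0,1)$. By scaling and Chebyshev's inequality, for every ball $B$ of radius $\ell$,
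\begin{equation}\label{A1}
\Big(\ell^{-N}\big|B\cap\{I(f\chi_{2B})\ge\tfrac12\}\big|\Big)^\theta\le\gm\ell^{p\beta-N}\int_{2B}f^\beta dx .
\end{equation}
Taking $B=B_2$, we get
\begin{equation}\label{A2}
|E|^\theta\le\gm\,\cC(E)\le\gm\qquad\text{for all measurable }E\subset B_2 .
\end{equation}

\medskip\noindent\emph{The Fefferman--Phong inequality.}
By \cite{CF}, if $1<r\le N/p$ and $V\ge0$, then for $\vp\in W^{1,p}_o(B_2)$
\[
\int V|\vp|^pdx\le\gm(r)\sup_{y,\ell}\,\ell^p\Big(\ell^{-N}\int_{B_\ell(y)}V^rdx\Big)^{1/r}\int|D\vp|^pdx .
\]
We take $V=g^{2-p}$ and $r=\min\{\beta,N/p\}$. Up to a constant, only $y\in B_2$ and $\ell\le4$ matter in the supremum. For such a ball $B$, the function $f=\gm\ell^{-p}\chi_{B\cap B_2}$ shows that $\cC(B\cap B_2)\le\gm\ell^{N-p\beta}$. By H\"older's inequality,
\begin{equation}\label{A3}
\int g^{2-p}|\vp|^pdx\le\gm[g]^{2-p}\int|D\vp|^pdx .
\end{equation}

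\medskip\noindent\emph{An elliptic estimate.}
Let $g$ be bounded, and let $\phi\in W^{1,p}_o(B_2)$ solve $-\Delta_p\phi=g$. The Wolff potential estimate of \cite{KM}, in the global form of \cite[\S~2]{PV}, states that
\[
\phi(x)\le\gm\int_0^8\Big(\ell^{p-N}\int_{B_\ell(x)}g\Big)^{\beta'}\frac{d\ell}\ell .
\]
Since $\beta'>1$, the right-hand side is at most $\gm(Ig(x))^{\beta'}$. If $\|f\|_\beta=1$, then $\cC(B_2\cap\{If>s\})\le s^{-\beta}$. Therefore
\[
\int f\,Ig=\int g\,If\le\int_0^\infty\min\{\|g\|_1,[g]s^{-\beta}\}\,ds=\gm[g]^{1/\beta}\|g\|_1^{1/\beta'}.
\]
By duality we conclude that
\begin{equation}\label{A4}
\|\phi\|_1\le\gm[g]^{\beta'-1}\|g\|_1 .
\end{equation}

\medskip\noindent\emph{The Muckenhoupt--Wheeden inequality.}
In its local form \cite[Theorem~3.6.2]{AH}, this inequality bounds the $L^{\beta'}$ norm of the Bessel potential of order $p$ by that of the truncated fractional maximal function. The Bessel and Riesz kernels are comparable on bounded sets, so
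\begin{equation}\label{A5}
\|I\nu\|_{L^{\beta'}(B_2)}\le\gm\Big\|\sup_{\ell\le1/3}\ell^{p-N}\int_{B_\ell(\cdot)}\nu\,dy\Big\|_{L^{\beta'}(\R^N)} .
\end{equation}

\begin{thebibliography}{99}
\bibitem{AH} D.R. Adams and L.I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, Berlin, 1996.
\bibitem{AP} B. Avelin and M. Parviainen, Wiener's criterion and resolutivity for the $p$-parabolic equation, arXiv:2610.26466.
\bibitem{BC} Ph. B\'enilan and M.G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981, 23--39.
\bibitem{BBGP} A. Bj\"orn, J. Bj\"orn, U. Gianazza and M. Parviainen, Boundary regularity for degenerate and singular parabolic equations, \emph{Calc. Var. Partial Differential Equations} 52 (2015), 797--827.
\bibitem{Brezis} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, Amsterdam, 1973.
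\bibitem{CF} F. Chiarenza and M. Frasca, A remark on a paper by C. Fefferman, \emph{Proc. Amer. Math. Soc.} 108 (1990), 407--409.
\bibitem{DB} E. DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, New York, 1993.
\bibitem{DH} E. DiBenedetto and M.A. Herrero, Non-negative solutions of the evolution $p$-Laplacian equation. Initial traces and Cauchy problem when $1<p<2$, \emph{Arch. Rational Mech. Anal.} 111 (1990), 225--290.
\bibitem{EG} L.C. Evans and R.F. Gariepy, Wiener's criterion for the heat equation, \emph{Arch. Rational Mech. Anal.} 78 (1982), 293--314.
\bibitem{GL} U. Gianazza and N. Liao, A boundary estimate for singular sub-critical parabolic equations, arXiv:2003.05066.
\bibitem{GLL} U. Gianazza, N. Liao and T. Lukkari, A boundary estimate for singular parabolic diffusion equations, arXiv:1703.04907.
\bibitem{KL} T. Kilpel\"ainen and P. Lindqvist, On the Dirichlet boundary value problem for a degenerate parabolic equation, \emph{SIAM J. Math. Anal.} 27 (1996), 661--683.
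\bibitem{KM} T. Kilpel\"ainen and J. Mal\'y, The Wiener test and potential estimates for quasilinear elliptic equations, \emph{Acta Math.} 172 (1994), 137--161.
\bibitem{KKKP} J. Kinnunen, R. Korte, T. Kuusi and M. Parviainen, Nonlinear parabolic capacity and polar sets of superparabolic functions, \emph{Math. Ann.} 355 (2013), 1349--1381.
\bibitem{Landis} E.M. Landis, Necessary and sufficient conditions for the regularity of a boundary point for the Dirichlet problem for the heat equation, \emph{Dokl. Akad. Nauk SSSR} 185 (1969), 517--520.
\bibitem{Mazya} V.G. Maz'ya, On the continuity at a boundary point of solutions of quasi-linear elliptic equations, \emph{Vestnik Leningrad. Univ.} 25 (1970), 42--55.
\bibitem{PV} N.C. Phuc and I.E. Verbitsky, Quasilinear and Hessian equations of Lane--Emden type, \emph{Ann. of Math.} 168 (2008), 859--914.
\bibitem{Pierre} M. Pierre, Nonlinear fast diffusion with measures as data, in \emph{Nonlinear Parabolic Equations: Qualitative Properties of Solutions}, Pitman Res. Notes Math. Ser. 149, 1987, 179--188.
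\end{thebibliography}
\end{document}
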